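\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\GD}{\mathcal G}
\newcommand{\dd}{\mathbf d}
\newcommand{\Ks}{\mathsf K}
\newcommand{\Ts}{\mathsf T}
\newcommand{\Fb}{\mathbf F}
\newcommand{\Pd}{P_{\mathrm{dimer}}}
\newcommand{\vs}{\mathsf v}
\newcommand{\ws}{\mathsf w}
\newcommand{\zs}{\mathsf z}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\title{From the Periodic Ising Model to Spanning Forests:\\ an Explicit Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Tili\`ere related the configurations of the critical $Z$-invariant Ising model on a periodic isoradial graph $G$ to cycle rooted spanning forests. We remove the assumptions of criticality and of $Z$-invariance. For arbitrary periodic ferromagnetic coupling constants, we construct positive conductances and non-negative masses on $G$ itself, whose Laplacian has the characteristic polynomial of the Ising model. The masses vanish exactly at criticality. We then use random local moves to couple the double Ising model with a wired spanning forest of $G$, in such a way that the two height functions stay within a bounded distance on the whole plane.
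\end{abstract}

\section{Introduction}

Fisher \cite{Fisher} showed that the Ising model on a planar graph $G$ can be encoded by dimers on a decorated graph $\GD$. When $G$ and the coupling constants are $\ZZ^2$-periodic, the model is governed by a Laurent polynomial, the \emph{dimer characteristic polynomial}. For the critical $Z$-invariant coupling constants of an isoradial graph, Boutillier and de Tili\`ere \cite{BdT10} found that it is proportional to the characteristic polynomial of a Laplacian, which counts \emph{cycle rooted spanning forests} (CRSFs). De Tili\`ere \cite{dT13} explained this identity by attaching to each CRSF of $G/\ZZ^2$ a family of CRSFs of $\GD/\ZZ^2$ with complex weights. She also suggested using the height function of spanning trees to study the double Ising model.

The relation was later extended to finite domains \cite{dT16}, and to off-critical $Z$-invariant models \cite{BdTR19,dT21}, where the Laplacian acquires a mass. In the periodic setting these models have spectral curves of genus $0$ or $1$; see \cite{dTR26} for the classification in genus $1$. They form a thin family: on the square lattice with period $n\times n$, they depend on $O(n)$ parameters out of $2n^2$. In higher genus, George described separately the spectral data of Ising models \cite{Geo24} and of massless networks \cite{Geo19}, but we know of no relation between the configurations of the two models. Here is an informal version of our main result; the precise one is Theorem~\ref{thm:main}.

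\begin{thm}\label{thm:intro}
Consider an Ising model on a $\ZZ^2$-periodic isoradial graph $G$, with arbitrary periodic positive coupling constants. Its dimer characteristic polynomial is proportional to that of a massive Laplacian on $G$, which is massless if and only if the model is critical. Moreover, the double Ising model can be coupled with the associated wired spanning forest of $G$ so that the difference of their height functions is bounded by a deterministic constant.
\end{thm}

Some comments are in order.
\begin{itemize}
\item Isoradiality only restricts the graph. The theorem covers the square, triangular and hexagonal lattices with any periodic coupling constants, at any temperature.
\item The correspondence of \cite{dT13} relies on cancellations between complex weights, whereas ours is a coupling of probability measures. In particular the two height functions have the same scaling limits, see Remark~\ref{rem:scaling}. The coupling lives in the plane, and is obtained from limits of explicit finite algorithms.
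\item On the torus, we show that the correspondence of \cite{dT13} itself extends to arbitrary coupling constants (Proposition~\ref{prop:torus}). This contains the main theorem of \cite{dT13}. It puts weights on the oriented edges of both the forest and its dual, so it does not by itself produce a Laplacian.
\item We also prove that every centrally symmetric Harnack curve is the spectral curve of a massive Laplacian (Theorem~\ref{thm:harnack}). This was known in genus $1$ \cite[Theorem 26]{BdTR17}; for the massless case see \cite[Section 7.4]{Ken12} and \cite{Geo19}, and for the converse see \cite{Ken19}. The polynomial identity therefore holds for the Ising model on \emph{any} periodic planar graph, with the Laplacian living on an auxiliary isoradial graph. We do not construct the coupling in that generality.
\end{itemize}

The proof uses Fock's weights \cite{Fock,BCdT}, which depend on a point of a real torus. The Ising model corresponds to one point of this torus, and we find another point corresponding to spanning forests. Sweeping a path across the graph translates the point, while changing heights by at most $3/4$. Finitely many sweeps lead from the first point to the second.

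\medskip
\noindent\textbf{Outline of the paper}
\begin{description}
\item[\normalfont Section \ref{sec:models}:] The two models, their polynomials and their height functions. Precise statements.
\item[\normalfont Section \ref{sec:fock}:] Fock's weights and the symmetry of the Ising spectral curve.
\item[\normalfont Section \ref{sec:laplacian}:] Construction of the conductances and masses.
\item[\normalfont Section \ref{sec:moves}:] Rhombus moves and their effect on measures and heights.
\item[\normalfont Section \ref{sec:proof}:] Construction of the coupling.
\item[\normalfont Section \ref{sec:torus}:] CRSFs of the Fisher graph for arbitrary coupling constants.
\end{description}

\section{Ising model and spanning forests}\label{sec:models}

This section introduces the objects to be compared, and states the results.

\subsection{Rhombi and train-tracks}

Let $G$ be a $\ZZ^2$-periodic isoradial graph with vertex set $V$ and dual vertex set $V^*$, and let $G_1=G/\ZZ^2$. The \emph{diamond graph} $G^\diamond$ has vertex set $V\cup V^*$. Its faces are non-degenerate unit rhombi, one for each edge of $G$, and we call its edges \emph{sides}. The corners of a rhombus are labeled $x_1,\dots,x_4$ counterclockwise, and its sides are $s_k=x_{k-1}x_k$, with indices modulo $4$.

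A \emph{train-track} is a bi-infinite chain of rhombi glued along opposite sides. Once oriented, it has a primitive homology class in $\ZZ^2$. We use the following standard facts, see \cite{KS}. Two train-tracks cross once if their classes are not proportional, and never otherwise. The graph distance in $G^\diamond$ between two vertices is the number of train-tracks separating them.

To an oriented side $(x,y)$ we attach the train-track crossing it with $x$ on its left. The unit vector $y-x$ only depends on this oriented train-track. Vectors belonging to different classes are distinct and come in the cyclic order of the classes, as one sees from the rhombi where train-tracks cross. The \emph{Newton polygon} $N_G$ is the convex polygon, centered at $0$, whose primitive boundary vectors are the classes of the oriented train-tracks of $G_1$.

\subsection{Characteristic polynomials}

For a periodic operator $A$, let $A_1(z,w)$ be its restriction to functions with \emph{multipliers} $(z,w)$, meaning that $f(x+n)=z^{n_1}w^{n_2}f(x)$ for $n\in\ZZ^2$.

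Let $J=(J_e)$ be periodic positive coupling constants. The \emph{Fisher graph} $\GD$ is obtained by replacing each vertex of $G$ by a ring of triangles, one for each incident edge. The edges coming from $G$, called \emph{long}, have weight $\coth J_e$, and the others have weight $1$. With $K$ a periodic Kasteleyn matrix of $\GD$, set
\[
\Pd(z,w)=\det K_1(z,w).
\]
Since $K$ is skew-symmetric, $\Pd(z,w)=\Pd(z^{-1},w^{-1})$. The Ising model is critical if and only if $\Pd$ has a zero on the unit torus \cite{CDC}.

For positive conductances $c$, write $(\Delta_cf)(x)=\sum_{y\sim x}c_{xy}(f(x)-f(y))$. A \emph{massive Laplacian} is an operator $\Delta=\Delta_\rho+m$, with periodic conductances $\rho>0$ and periodic masses $m\ge0$. By Forman's theorem \cite{Forman},
\[
\det\Delta_1(z,w)=\sum_F\ \prod_{e\in F}\rho_e\prod_{\text{roots }x}m_x\prod_{\text{cycles of class }(i,j)}(1-z^iw^j).
\]
The sum is over spanning subgraphs of $G_1$ in which each component is a rooted tree, or has a single cycle, oriented and non-contractible. When $m=0$, only oriented CRSFs remain.

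\subsection{Configurations and height functions}\label{sec:config}

\begin{defi}
In a \emph{Q-configuration}, every rhombus \emph{takes} two of its sides, and every side is taken exactly once. In a \emph{D-configuration}, every rhombus takes one of its corners, and every vertex of $G^\diamond$ is taken exactly once. We write $r\to x$ when $r$ takes $x$.
\end{defi}

\noindent\textbf{The double Ising model.} The height function of a Q-configuration is defined, up to a constant, by $h^Q(y)-h^Q(x)=\frac12$ whenever the side $xy$ is taken by the rhombus on the left of $(x,y)$. We extend it to sides by averaging over the two endpoints.

Q-configurations come from dimers on a bipartite graph $G^Q$. This graph has a square inside each rhombus, with one vertex next to each side, and a \emph{leg} joining the two vertices next to a given side. A side is taken by the rhombus containing the white vertex matched to the black end of its leg. The \emph{Ising weights} are $1$ on legs, $\tanh 2J_e$ on the two square edges parallel to $e$, and $1/\cosh 2J_e$ on the other two. This is the usual representation of the double Ising model \cite{Dub,BdT14}: in finite volume, the parity of $h^Q$ on $V$ is the product of two independent Ising configurations. The characteristic polynomial of this dimer model is $\Pd$, up to a constant, a monomial and the signs of $z,w$ \cite{Dub}.

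\medskip
\noindent\textbf{Spanning forests.} Given a D-configuration, draw in each rhombus the diagonal issuing from the corner that it takes. This gives a pair $(F,F^*)$ of dual oriented spanning forests of $G$ and $G^*$; it is Temperley's bijection \cite{KPW}. D-configurations are the dimer configurations of the graph $G^D$ joining each rhombus to its four corners. Their height function, which measures the winding of the forests, is defined on sides by
\begin{equation}\label{eq:hD}
h^D(s_k)-h^D(s_{k+1})=\frac{\text{angle of $r$ at }x_k}{2\pi}-\mathbf 1_{r\to x_k}.
\end{equation}

\noindent\textbf{Gibbs measures.} Suppose that each choice of each rhombus has a positive weight. A measure is \emph{Gibbs} if, given the choices made outside any finite set of rhombi, the remaining choices have probability proportional to the product of their weights. It is \emph{flat} if it is $\ZZ^2$-invariant and the height almost surely grows sublinearly. An ergodic measure is flat exactly when its average slope is zero.

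Both $G^Q$ and $G^D$ are minimal bipartite graphs, with one zig-zag path for each oriented train-track, so both have Newton polygon $N_G$ \cite{GK}. We use the following results of \cite{She,KOS}, valid for periodic positive weights.
\begin{itemize}
\item The average slopes of invariant measures fill a translate of the Newton polygon, in suitable fixed coordinates. Each interior slope is that of exactly one ergodic Gibbs measure.
\item Inverting the Kasteleyn operator by Fourier integration over $\{|z|=\lambda_1,|w|=\lambda_2\}$ defines a determinantal ergodic Gibbs measure. Its slope is the point of the polygon given by the gradient of the Ronkin function at $\log\lambda$.
\end{itemize}
Since $-h^Q$ is a height function whenever $h^Q$ is, the polygon of Q-slopes is centered at $0$. The \emph{double Ising measure} $\mu_J$ is the law of the Q-configuration under the ergodic Gibbs measure of slope $0$ for the Ising weights.

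\subsection{Statement of the results}

We write $\lambda^n=\lambda_1^{n_1}\lambda_2^{n_2}$, and identify a function with the operator of multiplication by it.

\begin{thm}\label{thm:main}
Let $G$ be a $\ZZ^2$-periodic isoradial graph with periodic coupling constants $J>0$. There are positive conductances $c$ on $G$, a positive function $H$ on $V$ and $\lambda\in(0,\infty)^2$, with $c_{e+n}=\lambda^{2n}c_e$ and $H_{x+n}=\lambda^nH_x$, such that the following holds.
\begin{enumerate}
\item The operator $\Delta=H^{-1}\Delta_cH^{-1}$ is a massive Laplacian. For some constant $C\ne0$ and some choice of the two signs,
\[
\Pd(\pm z,\pm w)=C\det\Delta_1(z,w).
\]
\item The masses vanish if and only if the Ising model is critical. In that case $H$ is constant and $c$ is periodic.
\item There are an integer $N$ and a $\ZZ^2$-invariant coupling of $\mu_J$ with a random D-configuration $(F,F^*)$, such that the unoriented forest $F$ is the wired spanning forest of $(G,c)$, and almost surely, for a suitable additive constant,
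\[
|h^Q(s)-h^D(s)|\le \tfrac34N\qquad\text{for every side }s.
\]
\end{enumerate}
\end{thm}

The conductances are given by Equation~\eqref{eq:c}. At criticality the network is recurrent, and $F$ is its weighted uniform spanning tree. For the critical $Z$-invariant model one gets $N=1$ and $c_e=\tan\theta_e$, where $\theta_e$ is the half-angle of the rhombus at an endpoint of $e$.

\begin{thm}\label{thm:harnack}
Let $P(z,w)=P(z^{-1},w^{-1})$ define a Harnack curve, and let $G$ be any periodic isoradial graph with the same Newton polygon. Then $P(\pm z,\pm w)=C\det\Delta_1(z,w)$ for some massive Laplacian on $G$, some $C\neq0$ and some choice of signs.
\end{thm}

Such a graph $G$ always exists \cite{GK,KS}. The polynomial of a ferromagnetic Ising model on any periodic planar graph, with faces being discs, defines a Harnack curve \cite{Dub,KO,CDC}. Theorem~\ref{thm:harnack} thus applies to it.

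\section{Fock's weights}\label{sec:fock}

We first collect the results that we need from the literature, and then specialize them to $G^Q$ and $G^D$.

\subsection{M-curves}

An \emph{M-curve} is a compact Riemann surface $\Sigma$ of genus $g$ with an anti-holomorphic involution $\zeta\mapsto\bar\zeta$ fixing $g+1$ circles $A_0,\dots,A_g$. These circles cut $\Sigma$ into two planar halves. Take $A_1,\dots,A_g$ as $A$-cycles and a base point on $A_0$. Let $\Theta$ be the Riemann theta function, which is even, and $E$ the prime form. Inside $\Theta$, points and divisors stand for their images under the Abel map. When $g=0$, we have $\Theta=1$. The following facts are in \cite{Fay} and \cite[Section 2]{BCdT}.
\begin{enumerate}
\item[(T1)] The Abel map sends $A_0$ to $\RR^g/\ZZ^g$, where $\Theta$ is positive. Cut $A_0$ at a point and lift it to an interval of the universal cover. Then $E(a,b)=-E(b,a)>0$ when $a$ precedes $b$ in this interval.
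\item[(T2)] For $u\in\RR^g/\ZZ^g$, the zero divisor of $\zeta\mapsto\Theta(u-\zeta)$ is \emph{standard}: it consists of one point on each of $A_1,\dots,A_g$. Every standard divisor arises in this way.
\item[(T3)] (Fay's identity.) For $v\in\mathbb C^g$, the bracket $[a,b]=E(a,b)\Theta(v+a+b)$ satisfies
\[
[a,b][a',b']-[a,a'][b,b']+[a,b'][b,a']=0.
\]
\end{enumerate}

The next statement combines \cite{KO}, \cite[Theorem 7.3]{GK}, \cite{Fock} and \cite[Theorem 49, Remark 50]{BCdT}.

\begin{thm}\label{thm:fock}
Consider periodic positive weights on a minimal bipartite graph, with characteristic polynomial $P$.
\begin{enumerate}
\item $P$ is irreducible and defines a Harnack curve, whose normalization $\Sigma$ is an M-curve.
\item Each zig-zag path $Z$ of the torus has an \emph{angle} $\alpha_Z\in A_0$. Paths of different classes have distinct angles, in the cyclic order of the classes. The divisor of $z^{n_1}w^{n_2}$ is $\sum_Z(n\wedge[Z])\alpha_Z$. For $n=[Z]$, the modulus of this monomial at $\alpha_Z$ is the alternating product of the weights along $Z$.
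\item For some $t\in\RR^g/\ZZ^g$, the weights are gauge equivalent to
\[
\frac{|E(\alpha,\beta)|}{\Theta(t+\dd(f))\,\Theta(t+\dd(f'))}.
\]
Here $\alpha,\beta$ are the angles of the two zig-zag paths using the edge, and $f,f'$ are the adjacent faces. The divisor $\dd$ decreases by $\alpha_Z$ when $Z$ is crossed from left to right.
\end{enumerate}
\end{thm}

\subsection{Symmetry of the Ising spectral curve}

Apply Theorem~\ref{thm:fock} to the Ising weights on $G^Q$, and call $t_J$ the resulting value of $t$. The map $(z,w)\mapsto(z^{-1},w^{-1})$ lifts to a holomorphic involution $\sigma$ of $\Sigma$, which commutes with conjugation. We let zig-zag paths turn left at white vertices, and denote by $\alpha(x,y)$ the angle of the one crossing the side $xy$ with $x$ on its left. Then
\begin{equation}\label{eq:d}
\dd(y)-\dd(x)=\alpha(y,x)-\alpha(x,y).
\end{equation}
We set $\dd(x_0)=0$ at some $x_0\in V$.

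\begin{lem}\label{lem:angles}
The following properties hold, after replacing $(z,w)$ by $(z^{-1},w^{-1})$ if necessary.
\begin{enumerate}
\item[\rm(A1)] $\alpha(x,y)$ only depends on the oriented train-track of $G_1$ attached to $(x,y)$. Different classes have distinct angles, in the cyclic order of the classes.
\item[\rm(A2)] $\alpha(y,x)=\sigma\alpha(x,y)$.
\item[\rm(A3)] $\dd(x+n)-\dd(x)=-\dv(z^{n_1}w^{n_2})$.
\end{enumerate}
\end{lem}

\begin{proof}
(A1) and (A3) restate Point 2 of Theorem~\ref{thm:fock}. Property (A2) also appears in \cite{Geo24}; here is a proof. Let $\chi=z^{n_1}w^{n_2}$, where $n$ is the class of the train-track. The two zig-zag paths following this train-track go around each square on opposite sides. Read in the same direction, they meet the two weights of the square in opposite orders, so their alternating products are inverse to each other. Hence $|\chi|$ takes the same value at $\alpha(y,x)$ and at $\sigma\alpha(x,y)$.

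The zeros of $\chi$ lie in one arc of $A_0$ and its poles in another. Our two points lie in the same one of the two gaps between these arcs. The form $d\chi/\chi$ vanishes twice on each of $A_1,\dots,A_g$, and once between any two consecutive zeros, or consecutive poles, of $\chi$. By counting degrees, it has no other zero. So $|\chi|$ is strictly monotone on each gap, and the two points coincide.
\end{proof}

\subsection{The weights $Q(t)$ and $D(u)$}

In a rhombus $r$, set $a_k=\alpha(x_k,x_{k+1})$. The points $a_1,\dots,a_4$ are distinct and cyclically ordered, and $a_{k+2}=\sigma a_k$. By \eqref{eq:d}, we can extend $\dd$ to sides by $\dd(xy)=\dd(x)-\alpha(x,y)$, and to rhombi in such a way that
\[
\dd(x_k)=\dd(r)+a_k+a_{k+1},\qquad \dd(s_k)=\dd(r)+a_k.
\]
Given $t\in\RR^g/\ZZ^g$, write $E_{ij}=|E(a_i,a_j)|$ and $\Theta_{ij}=\Theta(t+\dd(r)+a_i+a_j)$.

\begin{defi}
The weights $Q(t)$ on Q-configurations are
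\[
r\to\{s_k,s_{k+1}\}:\ E_{k,k+1}\Theta_{k+2,k+3},\qquad
r\to\{s_k,s_{k+2}\}:\ E_{k+1,k+3}\Theta_{k,k+2}.
\]
For $u\in\RR^g/\ZZ^g$, the weights $D(u)$ on D-configurations are $r\to x_k:\ |\Ks(r,x_k)|$, where
\[
\Ks(r,x_k)=\frac{E(a_k,a_{k+1})}{\Theta(u+\dd(s_k))\,\Theta(u+\dd(s_{k+1}))}.
\]
\end{defi}

These weights are positive by (T1), and periodic by (A3) and Abel's theorem.

\begin{lem}\label{lem:Q}
Fock's weights on $G^Q$ with parameter $t$ induce the weights $Q(t)$, up to one factor per rhombus. Consequently $Q(t)$ has a flat Gibbs measure $\mu_t$ for every $t$, and we may take $\mu_{t_J}=\mu_J$.
\end{lem}

\begin{proof}
Label $r$ so that its white vertices are next to $s_2$ and $s_4$. The square face then carries the divisor $\dd(r)+a_2+a_4$. At each white vertex, multiply Fock's weights by the theta values of the three adjacent faces. The first white vertex now takes $s_1,s_2,s_3$ with respective weights $E_{14}\Theta_{23}$, $E_{13}\Theta_{24}$, $E_{34}\Theta_{12}$. The second takes $s_3,s_4,s_1$ with weights $E_{23}\Theta_{14}$, $E_{13}\Theta_{24}$, $E_{12}\Theta_{34}$.

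Every pair of sides thus gets $E_{13}\Theta_{24}$ times its weight in $Q(t)$. This is immediate for five of the pairs, and follows from (T3) for $\{s_1,s_3\}$. Take for $\mu_t$ the image of the ergodic Gibbs measure of slope $0$.
\end{proof}

\section{Construction of the Laplacian}\label{sec:laplacian}

In this section we find a value of $u$ for which $D(u)$ is a model of spanning forests. We only use a centrally symmetric Harnack curve $\{P=0\}$ with Newton polygon $N_G$, and angles satisfying (A1)--(A3).

Condition \eqref{eq:prym} below is the one found by George \cite{Geo19} for massless networks. The quadratic form of Lemma~\ref{lem:split} is in the spirit of Mumford \cite{Mum}. Trading masses for non-periodic conductances is a Doob transform, as in \cite{dT21,Rey}.

\subsection{Choice of the parameter $u$}

The involution $\sigma$ sends the angles of each class to those of the opposite class. It therefore preserves $A_0$ with its orientation, and hence each half of $\Sigma$. Collapse each boundary circle of one half to a point. We get a non-trivial orientation preserving involution of the sphere, which has exactly two fixed points. One of them is $A_0$, and there are two cases for the other.

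\begin{description}
\item[\normalfont Case 1.] $\sigma$ fixes a non-real point $q$, and exchanges $A_1,\dots,A_g$ in pairs. Set $q'=\bar q$. Let $\omega$ be the differential with zero $A$-periods and simple poles at $q,q'$, of residues $i,-i$.
\item[\normalfont Case 2.] $\sigma$ preserves one oval, say $A_1$, and exchanges the others in pairs. It preserves the orientation of $A_1$, so it has no fixed point there. Pick any $q\in A_1$ and set $q'=\sigma q$. Let $\omega$ be the holomorphic differential with period $1$ on $A_1$ and $0$ on $A_2,\dots,A_g$.
\end{description}

By uniqueness, $\omega$ is real and $\sigma^*\omega=\omega$. Its period on each exchanged oval is zero, so it has at least two zeros there. By counting degrees, these are all its zeros.

For each pair $\{A_j,\sigma A_j\}$ of exchanged ovals, let $b_j,b_j'$ be the zeros on $A_j$. Let $\mathsf D$ be the sum over pairs of $b_j+\sigma b'_j$, to which we add $q'$ in Case 2. Then $\mathsf D$ is standard, and in both cases
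\begin{equation}\label{eq:prym}
\dv\omega=\mathsf D+\sigma \mathsf D-q-q'.
\end{equation}
By (T2), there is a real $u_*$ such that $\Theta(u_*-\zeta)$ has zero divisor $\mathsf D$. In the rest of this section, $u=u_*$.

\subsection{Two vectors in the kernel}

For $x\in V\cup V^*$, write $\dd(x)=\sum_a\dd(x)_a\,a$, and define as in \cite{Fock,BCdT}
\begin{equation}\label{eq:psi}
\psi_x(\zeta)=\frac{\Theta(u+\dd(x)-\zeta)}{\Theta(u-\zeta)}\prod_aE(a,\zeta)^{-\dd(x)_a}.
\end{equation}
This is a meromorphic function on $\Sigma$. Its divisor is $\mathsf D_x-\mathsf D-\dd(x)$, where $\mathsf D_x$ is standard.

For every rhombus, $\sum_k\Ks(r,x_k)\psi_{x_k}=0$. Indeed, take $v=u+\dd(r)-\zeta$ in (T3), and let $\Phi(a,b)=[a,b]/([a,\zeta][b,\zeta])$. Then (T3) says that $\Phi(a,b)+\Phi(b,b')=\Phi(a,b')$. Our sum is a multiple of $\sum_k\Phi(a_k,a_{k+1})$, which is zero.

We obtain two vectors $\phi,\phi^*$ in the kernel of $\Ks$ by setting
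\begin{align*}
\phi_x&=\psi_x(q)+\psi_x(q'),& \phi^*_x&=\psi_x(q)-\psi_x(q')&&\text{in Case 1},\\
\phi_x&=\psi_x(q),& \phi^*_x&=\Res_{q'}\psi_x\omega&&\text{in Case 2}.
\end{align*}

\begin{lem}\label{lem:split}
The support of $\phi$ is exactly $V$, and that of $\phi^*$ is exactly $V^*$.
\end{lem}

\begin{proof}
By (A2), $\sigma\dd(y)=-\dd(y)$. By \eqref{eq:prym}, the differential $\psi_x\,(\psi_y\circ\sigma)\,\omega$ has divisor
\[
\mathsf D_x+\sigma \mathsf D_y+\dd(y)-\dd(x)-q-q'.
\]
The sum of its residues at $q$ and $q'$ is $\frac i2(\phi_x\phi_y^*+\phi_x^*\phi_y)$ in Case 1. In Case 2 it is $\phi_x\phi_y^*+\phi_x^*\phi_y$, because $\sigma^*\omega=\omega$.

If $y=x$ there is no other pole, so $\phi_x\phi^*_x=0$. If $xy$ is a side, there is exactly one other pole, at $\alpha(x,y)$. It is simple, and is not cancelled since standard divisors avoid $A_0$. So $\phi_x\phi_y^*+\phi_x^*\phi_y\ne0$.

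Thus exactly one of $\phi,\phi^*$ is non-zero at each vertex, and the two alternate along sides. Finally $\psi_{x_0}=1$, so $\phi_{x_0}\ne0$.
\end{proof}

\subsection{Conductances and masses}

Orient the edges of $G$ periodically, and label the rhombus $r$ of an edge $e$ so that $e=(x_1,x_3)$. By Lemma~\ref{lem:split},
\begin{equation}\label{eq:two}
\Ks(r,x_1)\phi_{x_1}=-\Ks(r,x_3)\phi_{x_3},\qquad
\Ks(r,x_2)\phi^*_{x_2}=-\Ks(r,x_4)\phi^*_{x_4}.
\end{equation}
Hence the following non-zero number does not depend on the orientation of $e$:
\begin{equation}\label{eq:c}
c_e=\frac{\Ks(r,x_1)\,\phi_{x_1}}{\Ks(r,x_2)\,\phi^*_{x_2}}.
\end{equation}

\begin{prop}\label{prop:lap}
After multiplying $\phi^*$ by a constant, the following holds.
\begin{enumerate}
\item All $c_e$ are positive. The weights $D(u_*)$ are gauge equivalent to the weights $c_e$ for primal corners and $1$ for dual corners.
\item There are $\lambda$ and $H>0$ with $c_{e+n}=\lambda^{2n}c_e$ and $H_{x+n}=\lambda^nH_x$, such that $\Delta=H^{-1}\Delta_cH^{-1}$ is a massive Laplacian.
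\item $P(\pm z,\pm w)=C\det\Delta_1(z,w)$ for some $C\ne0$ and some choice of signs.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Point 1.} Let $xy$ be a side with $x\in V$. Let $r,r'$ be the rhombi on the left and right of $(x,y)$, with edges $e,e'$. By \eqref{eq:two},
\[
\frac{c_e}{c_{e'}}=-\frac{\Ks(r,x)\Ks(r',y)}{\Ks(r,y)\Ks(r',x)}.
\]
The four prime forms involved are $E(a,b)$, $E(b,\sigma a)$, $E(\sigma a,b')$, $E(b',a)$, where $a=\alpha(x,y)$ and the points $a,b,\sigma a,b'$ are cyclically ordered. By (T1), exactly one of them is negative. So $c_e/c_{e'}>0$, and rescaling $\phi^*$ makes all $c_e$ positive.

Multiply the column $x$ of $\Ks$ by $\phi_x$ or $\phi_x^*$, whichever is non-zero, and divide the row $r$ by $\Ks(r,x_4)\phi^*_{x_4}$. The operator becomes $(c\nabla,\nabla_*)$, where
\[
\nabla f(e)=f(x_3)-f(x_1),\qquad \nabla_*f(e)=f(x_4)-f(x_2).
\]
This proves Point 1. Since $\nabla^{T}\nabla_*=0$ and $\nabla^Tc\nabla=\Delta_c$, it also shows that
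\begin{equation}\label{eq:harm}
\Delta_c\bigl(\psi(\zeta)/\phi\bigr)=0\quad\text{on }V.
\end{equation}

\emph{Point 2.} By (A3), $\psi$ has multipliers $(\kappa_1z,\kappa_2w)$ for some constants $\kappa_1,\kappa_2$. The numbers $z(q),w(q)$ are real and non-zero, and equal to $\pm1$ in Case 1. In both cases, $\phi$ has multipliers $(\kappa_1z(q),\kappa_2w(q))$ and $\phi^*$ has multipliers $(\kappa_1/z(q),\kappa_2/w(q))$. Hence $c_{e+n}=\lambda^{2n}c_e$, with $\lambda=(|z(q)|,|w(q)|)$.

Let $\tilde H_x=(\sum_{e\ni x}c_e)^{1/2}$. The operator $L=\tilde H^{-1}\Delta_c\tilde H^{-1}$ is periodic, symmetric and non-negative definite, with negative entries on edges. By the Perron--Frobenius theorem, there are a positive periodic function $\varphi$ and a number $\ell_0\ge0$ such that $L\varphi=\ell_0\varphi$. Set $H=\tilde H/\varphi$. Then $\Delta=\varphi L\varphi$ is the massive Laplacian with $\rho_{xy}=c_{xy}/(H_xH_y)$ and $m=\ell_0\varphi^2$.

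\emph{Point 3.} The operator $\Ts=(c\nabla H^{-2},\nabla_*)$ is a periodic Kasteleyn operator of $G^D$, and
\begin{equation}\label{eq:T}
\nabla^T\Ts=(H\Delta H^{-1},0).
\end{equation}
The first block is the transpose of the Laplacian with weights $c_{xy}/H_x^2$ on oriented edges. By Forman's theorem and Temperley's bijection on the torus (\cite{KPW}, \cite[Section 5.1]{dT13}), we have, up to a signed monomial,
\begin{equation}\label{eq:detT}
\det\Ts_1(\lambda_1z,\lambda_2w)=\det\Delta_1(z,w).
\end{equation}
So $\det\Delta_1$, which is centrally symmetric, has Newton polygon $N_G$.

By \eqref{eq:harm}, the non-zero function $H\psi(\zeta)/\phi$ is in the kernel of $\Delta$. Its multipliers are $(\pm z(\zeta),\pm w(\zeta))$, the signs being those of $z(q)$ and $w(q)$. Thus the irreducible polynomial $P(\pm z,\pm w)$ divides $\det\Delta_1$. The two have the same Newton polygon, so they are proportional.
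\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
The normalization of a Harnack curve is an M-curve. Its points at infinity lie on $A_0$, in the cyclic order of the edges of the Newton polygon. Counted with multiplicity, there are as many on each edge as there are oriented train-tracks of the corresponding class \cite{KO,BCdT}. Match points with train-tracks arbitrarily for one class in each pair of opposite classes, and use (A2) for the other. Then (A1) and (A3) hold, with $\dd$ defined by \eqref{eq:d}, and Proposition~\ref{prop:lap} applies.
\end{proof}

\section{Rhombus moves}\label{sec:moves}

We now turn the weights $Q(t)$ into the weights $D(t+p)$, for a point $p\in A_0$, one rhombus at a time. This amounts to pulling an additional zig-zag path of angle $p$ across the graph, as in Baxter's use of $Z$-invariance. Lemma~\ref{lem:move} is an instance of the invariance of Fock's weights under local moves \cite{Fock,BCdT}, which we check directly. Turning such an identity into a Markov step is the bijectivisation procedure of \cite{BuP}. In the $Z$-invariant case, a matrix relation between $G^Q$ and $G^D$ is proved in \cite{dT21}.

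\subsection{Paths and regions}

Fix two classes of oriented train-tracks which are consecutive in the cyclic order, and train-tracks $T_1,T_2$ in these classes. Let $I\subset A_0$ be the open arc between the angles of the first class and those of the second. Rotate the plane so that the upward direction lies strictly between the unit vectors of the first class and those of the second.

No side is then vertical. Label each rhombus so that the upward direction points into it from $x_4$. Its left, top and right corners are $x_3,x_2,x_1$. Its lower sides are $s_4,s_1$ and its upper sides are $s_3,s_2$. By (A1), for every $p\in I$ the points $a_1,a_2,a_3,a_4,p$ are cyclically ordered.

A \emph{path} now means a path of $G^\diamond$ all of whose steps go to the right. The two borders of $T_i$ are paths. Indeed, their steps all lie on the same side of the unit vector of $T_i$, and no vector of another class lies between this vector and the upward direction.

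Let $R=R_k$ be the closed region enclosed by two translates of $T_1$ and two translates of $T_2$. We choose them so that $R_k$ is within bounded distance of the dilation by $k$ of a fixed parallelogram. The region is bounded by a lower path $\gamma^-$ and an upper path $\gamma^+$ with common endpoints. It is convex for the graph distance, since a geodesic crosses no train-track twice.

\begin{lem}\label{lem:order}
Let $\gamma\ne\gamma^+$ be a path in $R$ joining the endpoints of $\gamma^\pm$. Then some rhombus of $R$ has both its lower sides on $\gamma$.
\end{lem}

\begin{proof}
Take a maximal portion of $\gamma$ lying strictly below $\gamma^+$. Each of its sides is the lower left or the lower right side of the rhombus above it. The first one is lower left, since its left endpoint is on $\gamma^+$, and similarly the last one is lower right. So a lower left side is somewhere followed by a lower right side. Both belong to the rhombus above their common vertex.
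\end{proof}

\subsection{Definition of the move}

Fix $t$ and $p\in I$, and let $\gamma$ be a path in $R$ joining the endpoints of $\gamma^\pm$.

\begin{defi}
In a \emph{$\gamma$-configuration} of $R$:
\begin{itemize}
\item each rhombus below $\gamma$ takes a corner, with the weights $D(t+p)$;
\item each rhombus above $\gamma$ takes two sides, with the weights $Q(t)$;
\item each side $s=xy$ of $\gamma$ takes either itself or one of its endpoints, with weights
\[
s\to s:\ |E(\alpha(x,y),\alpha(y,x))|\,\Theta(t+p+\dd(s)),\qquad
s\to x:\ |E(\alpha(x,y),p)|\,\Theta(t+\dd(y)).
\]
\end{itemize}
Every vertex on or below $\gamma$, and every side on or above $\gamma$, is taken exactly once, except that vertices of $\gamma^-$ and sides of $\gamma^+$ may remain untaken. The \emph{boundary condition} $b$ is the set of vertices of $\gamma^-$ and sides of $\gamma^+$ that are taken. We denote by $\PP_{\gamma,b}$ the Boltzmann measure on $\gamma$-configurations with boundary condition $b$.
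\end{defi}

Let $r$ be a rhombus as in Lemma~\ref{lem:order}, and let $\gamma'$ be obtained from $\gamma$ by replacing $s_4,s_1$ with $s_3,s_2$. In a $\gamma$-configuration, $r,s_4,s_1$ together take $s_4$, $s_1$ and a two-element subset $S$ of $\{x_3,x_4,x_1,s_2,s_3\}$. Let $Z^-(S)$ be the total weight of the ways of doing so. In a $\gamma'$-configuration, $r,s_3,s_2$ together take $x_2$ and a two-element subset $S$ of the same set. Let $Z^+(S)$ be the corresponding total weight.

\begin{defi}
The \emph{rhombus move} at $r$ erases the choices of $r,s_4,s_1$. It then draws choices for $r,s_3,s_2$ giving the same set $S$, with probability proportional to their weight.
\end{defi}

We extend the notation $E_{ij},\Theta_{ij}$ by setting $a_5=p$. The index $5$ is not reduced modulo $4$.

\begin{lem}\label{lem:move}
For all ten sets $S$, we have $Z^-(S)=\Theta_{14}\Theta_{15}\Theta_{45}\,Z^+(S)>0$. Consequently the rhombus move sends $\PP_{\gamma,b}$ to $\PP_{\gamma',b}$.
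\end{lem}

\begin{proof}
The weights of $r\to x_1,x_2,x_3,x_4$ are
\[
\frac{E_{12}}{\Theta_{15}\Theta_{25}},\qquad\frac{E_{23}}{\Theta_{25}\Theta_{35}},\qquad\frac{E_{34}}{\Theta_{35}\Theta_{45}},\qquad\frac{E_{14}}{\Theta_{45}\Theta_{15}},
\]
and those of the sides are
\[
\begin{array}{c|ccc}
&\text{itself}&\text{left endpoint}&\text{right endpoint}\\\hline
s_4=x_3x_4&E_{13}\Theta_{45}&E_{35}\Theta_{14}&E_{15}\Theta_{34}\\
s_1=x_4x_1&E_{24}\Theta_{15}&E_{45}\Theta_{12}&E_{25}\Theta_{14}\\
s_3=x_3x_2&E_{24}\Theta_{35}&E_{45}\Theta_{23}&E_{25}\Theta_{34}\\
s_2=x_2x_1&E_{13}\Theta_{25}&E_{35}\Theta_{12}&E_{15}\Theta_{23}
\end{array}
\]
Exchanging left and right acts on all weights by $1\leftrightarrow4$, $2\leftrightarrow3$, so six sets suffice. With $[ij]=E_{ij}\Theta_{ij}$, listing the possible choices gives
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c}
S&Z^-(S)/\Theta_{14}&\Theta_{15}\Theta_{45}Z^+(S)\\\hline
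s_2,s_3&E_{13}E_{23}E_{24}\Theta_{15}\Theta_{45}&\text{the same}\\
x_1,s_2&E_{12}E_{13}E_{25}\Theta_{34}\Theta_{45}&\text{the same}\\
x_4,x_1&E_{14}E_{15}E_{25}\Theta_{23}\Theta_{34}&\text{the same}\\
x_4,s_2&E_{13}\Theta_{34}\frac{[12][45]+[15][24]}{\Theta_{14}}&E_{13}E_{14}\Theta_{34}[25]\\
x_3,s_2&E_{13}E_{35}\Theta_{15}[24]&E_{13}\Theta_{15}\frac{[23][45]+[25][34]}{\Theta_{35}}\\
x_3,x_1&E_{25}E_{35}\Theta_{23}[14]&\Theta_{23}\frac{[15]([23][45]+[25][34])+[12][35][45]}{\Theta_{25}\Theta_{35}}
\end{array}
\]
The five points are cyclically ordered, so (T1) and (T3) give
\[
[12][45]+[15][24]=[14][25],\qquad [23][45]+[25][34]=[24][35].
\]
The first relation settles the fourth row, the second settles the fifth, and together they settle the sixth.

Since $Z^-(S)/Z^+(S)$ does not depend on $S$, the set $S$ and the choices untouched by the move have the same joint law under $\PP_{\gamma,b}$ and $\PP_{\gamma',b}$. The move samples the remaining choices from their conditional law under $\PP_{\gamma',b}$.
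\end{proof}

\subsection{Sweeping a region}

Start from a Q-configuration of the plane, with height function $h^Q$. Restrict it to $R$. Let each side of $\gamma^-$ take itself if it was taken by the rhombus below it, and take its left endpoint otherwise. This gives a $\gamma^-$-configuration. Perform rhombus moves until $\gamma^+$ is reached. We call this procedure a \emph{sweep}. At its end, every rhombus of $R$ takes a corner.

\begin{lem}\label{lem:height}
After a sweep, there is a function $h^D$ on the sides of $R$ satisfying \eqref{eq:hD} in every rhombus of $R$, and such that $|h^D-h^Q|\le\frac34$.
\end{lem}

\begin{proof}
Each side $s$ of $R$ makes a single choice during the sweep. Since moves preserve $S$, it takes itself exactly when it was initially taken by the rhombus below it. Let $x,y$ be its left and right endpoints, and let $\beta(s)\in(-\frac\pi2,\frac\pi2)$ be the argument of $y-x$. Set
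\[
\eta(s)=h^Q(s)+\tfrac12(\mathbf 1_{s\to x}-\mathbf 1_{s\to y}),\qquad h^D(s)=\eta(s)+\frac{\beta(s)}{2\pi}.
\]
The bound $\frac34$ is clear. From $h^Q(y)-h^Q(x)=-\frac12+\mathbf 1_{s\to x}+\mathbf 1_{s\to y}$, we get
\[
h^Q(x)=\eta(s)+\tfrac14-\mathbf 1_{s\to x},\qquad h^Q(y)=\eta(s)-\tfrac14+\mathbf 1_{s\to y}.
\]
Apply this to the two sides of a rhombus $r$ meeting at $x_4$, then at $x_1$, then at $x_3$. Using again that $S$ is preserved,
\[
\eta(s_4)-\eta(s_1)=\tfrac12-\mathbf 1_{r\to x_4},\quad
\eta(s_1)-\eta(s_2)=-\mathbf 1_{r\to x_1},\quad
\eta(s_3)-\eta(s_4)=-\mathbf 1_{r\to x_3}.
\]
The angles of $r$ at these corners are $\pi+\beta(s_4)-\beta(s_1)$, $\beta(s_1)-\beta(s_2)$ and $\beta(s_3)-\beta(s_4)$. This proves \eqref{eq:hD} at three corners. The fourth follows because both sides of \eqref{eq:hD} sum to zero over $k$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

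We first let the swept region grow, and then chain finitely many sweeps.

\subsection{Sweeping the plane}

Let $\mu$ be an invariant measure on Q-configurations. Sample from $\mu$ and sweep $R_k$. Translate both the input and the output by $-n$, where $n\in\ZZ^2$ is uniform subject to $x_0+n\in R_k$. By compactness, the joint law has subsequential local limits as $k\to\infty$.

\begin{prop}\label{prop:limit}
Any such limit is an invariant coupling of $\mu$ with a measure $\nu$ on D-configurations, under which $h^Q-h^D$ has oscillation at most $\frac32$. If $\mu$ is a flat Gibbs measure for $Q(t)$, then $\nu$ is a flat Gibbs measure for $D(t+p)$.
\end{prop}

\begin{proof}
Invariance holds because $R_k$ has area of order $k^2$ and perimeter of order $k$. The bound follows from Lemma~\ref{lem:height}, and it transfers flatness from $\mu$ to $\nu$. It remains to prove the Gibbs property. Below, $C$ denotes constants independent of $k$ and $\delta$.

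\emph{Step 1: comparison with Boltzmann measures.} Fix $\delta\in(0,1)$, take $k$ large, and let $\ell=\lceil3\delta k\rceil$. Let $\hat R$ be the set of rhombi having a corner at distance less than $\ell$ from $R$. At most $C\delta k^2$ of them are outside $R$. Let $\mathcal E$ be the event that $h^Q$ has oscillation at most $\delta k$ on $\hat R$. By flatness, $\mu(\mathcal E)\to1$.

Take a configuration in $\mathcal E$. Let $\xi$ be the associated $\gamma^-$-configuration and $b$ its boundary condition. Let $Z_b$ be the partition function of $\PP_{\gamma^-,b}$, and $\hat Z$ that of $Q(t)$ in $\hat R$, given the configuration outside $\hat R$. We claim that
\begin{equation}\label{eq:Z}
\hat Z\ge e^{-C\delta k^2}Z_b.
\end{equation}
Any $\gamma^-$-configuration $\xi'$ with boundary condition $b$ defines a Q-height function $h'$ on $R$, equal to $h^Q$ on $\gamma^+$. Among the first $j$ sides of $\gamma^-$, the number which take an endpoint is determined by $b$ up to $1$. Hence $|h'-h^Q|\le1$ on $\gamma^-$. For $x\in\gamma^\pm$ and $y$ at distance $\ell$ from $R$, we get
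\[
|h'(x)-h^Q(y)|\le\delta k+1\le\ell/2.
\]
Let $h''$ be equal to $h'$ on $R$, and to $h^Q$ at distance at least $\ell$ from $R$. By this inequality and the convexity of $R$, it is $\frac12$-Lipschitz. So $x\mapsto\min_y\{h''(y)+\frac12\mathrm{dist}(x,y)\}$ extends it to a Q-height function of the plane. Each extension comes from at most $3^{|\gamma^-|}$ configurations $\xi'$, and all weights are bounded above and below. This proves \eqref{eq:Z}.

By the Gibbs property of $\mu$, the conditional probability of $\xi$ given the outside of $\hat R$ is at most $e^{C\delta k^2}\,\mathrm{weight}(\xi)/\hat Z$. Together with \eqref{eq:Z}, this gives
\[
\mu(\{\xi\}\cap\mathcal E)\le e^{C\delta k^2}\,\PP_{\gamma^-,b}(\xi).
\]
By Lemma~\ref{lem:move}, the law of the output of the sweep, restricted to $\mathcal E$, is at most $e^{C\delta k^2}\sum_b\PP_{\gamma^+,b}$. This sum has at most $2^{Ck}$ terms.

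\emph{Step 2: concentration.} Let $B$ be a finite set of rhombi and $\varphi$ a local function of D-configurations. Let $Y$ be $\varphi$ minus its conditional expectation given the outside of $B$, computed with the weights $D(t+p)$. It is a bounded local function, and we must show that $\nu(Y)=0$.

Let $\bar Y_k$ be the average of the translates of $Y$ supported in the interior of $R_k$. Split these translates according to the cosets of a sufficiently sparse sublattice. Under $\PP_{\gamma^+,b}$, the translates in one coset are independent and centered, conditionally on all choices made outside the corresponding translates of $B$. By Hoeffding's inequality,
\[
\PP_{\gamma^+,b}(|\bar Y_k|>\varepsilon)\le Ce^{-\varepsilon^2k^2/C},
\]
uniformly in $b$. Taking $\delta$ much smaller than $\varepsilon^2$ in Step 1, we find that $\bar Y_k\to0$ in probability for the output of the sweep. Hence $\nu(Y)=0$.
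\end{proof}

\begin{lem}\label{lem:unique}
The polygon of D-slopes is centered at $0$. For each $u$, the weights $D(u)$ have exactly one flat Gibbs measure, denoted by $\nu_u$.
\end{lem}

\begin{proof}
By the first part of Proposition~\ref{prop:limit}, the polygon of D-slopes contains the polygon of Q-slopes. The two are translates of each other, so they are equal. The ergodic components of a flat Gibbs measure are Gibbs measures of slope $0$, which is an interior slope. They therefore all coincide with the unique such measure.
\end{proof}

\subsection{Identification of the forest}

\begin{lem}\label{lem:wsf}
Under $\nu_{u_*}$, the unoriented forest $F$ is the wired spanning forest of $(G,c)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:lap}, $\Ts$ is a Kasteleyn operator for weights gauge equivalent to $D(u_*)$. Let $\Ts^{-1}$ be its Fourier inverse on $\{|z|=\lambda_1,|w|=\lambda_2\}$. The Ronkin function of $\det\Delta_1$ is even. By \eqref{eq:detT}, the slope of the determinantal measure defined by $\Ts^{-1}$ is thus the center of the polygon. By Lemma~\ref{lem:unique}, this measure is $\nu_{u_*}$.

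An edge is in $F$ when its rhombus takes one of its two primal corners. Summing over these corners, we see that $F$ is determinantal with kernel $\sum_{x\in V}\Ts(e,x)\Ts^{-1}(x,e')$. By \eqref{eq:T}, the rows of $\Ts^{-1}$ indexed by $V$ are $H\Delta^{-1}H^{-1}\nabla^T$, where $\Delta$ is inverted on the unit torus. The kernel is therefore
\[
c\,\nabla\,(H^{-1}\Delta^{-1}H^{-1})\,\nabla^T.
\]
If $m\ne0$, expanding $\Delta^{-1}$ as a sum over walks shows that $H^{-1}\Delta^{-1}H^{-1}$ is the Green function of $\Delta_c$. If $m=0$, then $\Delta H=0$ makes $H$ a positive harmonic function of a recurrent network, so $H$ is constant. We then have the Fourier formula for the transfer current of a periodic network.

In both cases the kernel is the wired transfer current matrix of $(G,c)$. The wired spanning forest is the determinantal process with this kernel \cite{BP,BLPS}.
\end{proof}

\subsection{Conclusion}

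\begin{proof}[Proof of Theorem~\ref{thm:main}]
Point 1 follows from Lemma~\ref{lem:angles} and Proposition~\ref{prop:lap}.

If $m\neq0$, then $\Delta_1(z,w)$ is positive definite on the unit torus. If $m=0$, it is singular at $(1,1)$. By the criterion of \cite{CDC}, the model is critical exactly when $m=0$. We have just seen that $H$ is then constant, so that $\lambda=(1,1)$. This proves Point 2.

Consider the subgroup of $\RR^g/\ZZ^g$ generated by the differences $p-p'$, with $p,p'\in I$. No non-zero holomorphic differential vanishes on $I$, so the tangent vectors to the image of $I$ span $\RR^g$. By the inverse function theorem, the subgroup has non-empty interior. It is therefore the whole torus. Hence there are an odd integer $N$ and points $p_1,\dots,p_N\in I$ such that
\[
u_*=t_J+p_1-p_2+\dots+p_N.
\]
Consider the sequence of measures
\[
\mu_J=\mu_{t_J},\quad \nu_{t_J+p_1},\quad \mu_{t_J+p_1-p_2},\quad\dots,\quad\nu_{u_*}.
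\]
Any two consecutive terms are of the form $\mu_t$ and $\nu_{t+p}$, with $p\in I$. By Proposition~\ref{prop:limit} and Lemma~\ref{lem:unique}, they have an invariant coupling in which the difference of heights has oscillation at most $\frac32$.

Glue these $N$ couplings into a Markov chain. This gives an invariant coupling of $\mu_J$ and $\nu_{u_*}$ in which $h^Q-h^D$ has oscillation at most $\frac32N$. Together with Lemma~\ref{lem:wsf}, this proves Point 3.
\end{proof}

\begin{rem}
For the critical $Z$-invariant model we have $g=0$, so that $N=1$. The weights $D$ are proportional to $\sin\theta_e$ at primal corners and $\cos\theta_e$ at dual corners, which gives $c_e=\tan\theta_e$ up to a constant. One can also take $N=1$ when $g=1$, since $u_*$ then ranges over the whole circle as $q$ varies.
\end{rem}

\begin{rem}\label{rem:scaling}
Normalize $h^Q-h^D$ so that its supremum and infimum are opposite. It is then a bounded stationary field. By the mean ergodic theorem, for every continuous compactly supported function $\varphi$ of integral zero,
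\[
\delta^2\sum_s\varphi(\delta s)\,(h^Q-h^D)(s)\longrightarrow0\quad\text{in }L^2,\text{ as }\delta\to0.
\]
Thus any scaling limit of one height function, as a distribution modulo constants, is also a scaling limit of the other.
\end{rem}

\section{Cycle rooted spanning forests of the Fisher graph}\label{sec:torus}

We end with the construction of \cite{dT13} on the torus. Its combinatorial part does not involve the weights, and we use it as it stands. It consists of the following facts \cite[Sections 4.3, 5.1 and 6]{dT13}.

Let $(F,F^*)$ be a pair of dual oriented CRSFs, with cycles of class $\pm(i,j)$ and total class $2l(i,j)$. Set $\chi(F,F^*)=(-z^iw^j)^l$. The sum of $\chi$ over all duals of $F$ is Forman's product over the cycles of $F$. To each such pair $(\Fb,\Fb^*)$ on $G_1$ is attached an explicit family $\mathcal S(\Fb,\Fb^*)$ of pairs on $\GD_1=\GD/\ZZ^2$, on which $\chi$ equals $\chi(\Fb,\Fb^*)$. These families partition the \emph{essential} pairs, namely those in which no triangle with an outgoing long edge contains two edges of $F$.

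As in \cite{dT13}, the vertices of a triangle are $\vs,\ws,\zs$ in counterclockwise order, with $\vs$ on the long edge, and $K_{\vs\zs}=K_{\zs\ws}=K_{\ws\vs}=1$. Let $f$ be a nowhere vanishing vector in the kernel of $K$, with multipliers $(z_0,w_0)$. For an oriented edge $(x,y)$ of $G$, let $\xi_{xy}$ be the ratio $f_\ws/f_\zs$ in its triangle at $x$. Define periodic weights on oriented edges by
\[
\varrho(x,y)=\xi_{xy}-\xi_{xy}^{-1},\qquad \varrho(e^*)=\xi_{xy}+\xi_{yx}^{-1},
\]
where $e^*$ is the dual edge crossing $(x,y)$ from right to left. Give an oriented edge $(x,y)$ of $\GD$ the weight $K_{xy}f_y/f_x$, and let $W(F)$ be the product of these weights over $F$.

\begin{prop}\label{prop:torus}
For arbitrary periodic $J>0$, the polynomial $\Pd(z_0z,w_0w)$ is the sum of $W(F)\chi(F,F^*)$ over essential pairs. For every pair $(\Fb,\Fb^*)$ on $G_1$,
\[
\sum_{(F,F^*)\in\mathcal S(\Fb,\Fb^*)}W(F)=2^{|V(G_1)|}\prod_{xy\in E(G_1)}\frac{2}{(1+\xi_{xy})(1+\xi_{yx})}\ \prod_{e\in\Fb\cup\Fb^*}\varrho(e).
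\]
\end{prop}

\begin{proof}
In a ring of triangles, write $a_j=f_{\ws_j}$, $b_j=f_{\zs_j}$ and $\epsilon_j=K_{\ws_j\zs_{j+1}}$. The Kasteleyn condition gives $\prod_j\epsilon_j=-1$. Adding the equations $Kf=0$ at $\ws_j$ and $\zs_j$, we see that $y_j=a_j+\epsilon_jb_{j+1}$ satisfies $y_j=\epsilon_{j-1}y_{j-1}$. Hence $y_j=0$. The equations at $\ws$ and $\vs$ now give, in each triangle,
\begin{equation}\label{eq:f}
f_\vs=a+b,\qquad K_{\vs\vs'}f_{\vs'}=a-b,
\end{equation}
where primes refer to the triangle at the other end of the long edge.

Every vertex has one outgoing edge, so the denominators in $W$ contribute $1/(ab(a+b))$ per triangle. We omit them below.

The periodic matrix $f^{-1}Kf$ has zero row sums. Forman's theorem expands its determinant $\Pd(z_0z,w_0w)$ as the sum of $W\chi$ over all pairs. In a triangle with an outgoing long edge, the three two-edge configurations can be exchanged without affecting the classes of the cycles. Their weights $-(a+b)^2$, $b(a+b)$ and $a(a+b)$ sum to zero. So only essential pairs remain.

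A member of $\mathcal S(\Fb,\Fb^*)$ is specified by an orientation of each ring, and then by independent choices at the edges of $G_1$ \cite[Section 6.2]{dT13}. The local contributions are as follows.
\begin{itemize}
\item The edges joining the triangles of a ring give $\prod b_j$ if it is clockwise, and $\prod(-a_j)=-\prod b_j$ otherwise. The triangle through which $\Fb$ leaves the ring gives $a+b$, respectively $-(a+b)$. The two signs cancel.
\item An outgoing long edge gives $a-b$.
\item A triangle without an outgoing long edge has three configurations. Their total is $(a+b)b-b^2+ab$ or $(a+b)a+ab-a^2$, that is $2ab$ in both cases.
\item Suppose that $\Fb^*$ crosses $(x,y)$ from right to left. The long edge may be absent. It may leave $x$, and the triangle at $x$ then gives $(a+b)-b$ or $a$. It may leave $y$, and the triangle at $y$ then gives $-b'$ or $a'-(a'+b')$.
\end{itemize}
The total is thus the same for all $2^{|V(G_1)|}$ orientations of the rings. Apart from the factor $bb'$, an edge of $\Fb$ contributes
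\[
(a+b)(a-b)\,2a'b'=2aba'b'\,(a/b-b/a),
\]
and an edge of $\Fb^*$ contributes
\[
4aba'b'+2a'b'a(a-b)-2abb'(a'-b')=2aba'b'\,(a/b+b'/a').
\]
Restoring $bb'$ and the denominators gives the formula.
\end{proof}

\begin{rem}
A vector $f$ as above exists for all but finitely many points $(z_0,w_0)$ of the spectral curve. Indeed, the equations \eqref{eq:f} amount to $b+a/\cosh2J_e\pm a'\tanh2J_e=0$ at both ends of each long edge. These are the kernel equations of a Kasteleyn operator of $G^Q$ \cite{Dub}. They are solved by the analogues of the functions \eqref{eq:psi}, see \cite[Section 3.4]{BCdT}. Those functions are non-zero, and have different divisors on adjacent sides. So none of $a$, $b$, $a+b$ vanishes identically on $\Sigma$.

For the critical $Z$-invariant model, the conjugate of the kernel vector of \cite{dT13} has $\xi_{xy}=-e^{i\theta_{xy}}$. Then $\varrho=-2i\sin\theta_e$ on primal edges and $\varrho=-2\cos\theta_e$ on dual edges. The right-hand side of Proposition~\ref{prop:torus} becomes a constant times $\prod_{e\in\Fb}\tan\theta_e$, which is the main theorem of \cite{dT13}.
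\end{rem}

\end{document}
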